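\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Quot}{Quot}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{frontmatter}

\title{Resolution of reflexive sheaves on threefolds\\ by local quadratic transforms}
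\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(R,\m)$ be a regular local ring that contains a field and has perfect residue field. Along a sequence $\{R_n\}$ of local quadratic transforms of $R$, a reflexive $R$-module determines reflexive $R_n$-modules $M_n$, each the double dual of the extension of its predecessor. We prove that if the sequence is infinite, then the $M_n$ cannot all have an isolated singularity. It follows that a reflexive sheaf on a smooth threefold over a perfect field, or on a compact complex threefold, is made locally free by a canonical finite sequence of blow-ups of points. In particular, if $\dim R=3$, then every vector bundle on the punctured spectrum of $R$ extends to a vector bundle on an iterated point blow-up of $\Spec R$.
\end{abstract}

\begin{keyword}
Regular local ring \sep local quadratic transform \sep reflexive sheaf \sep punctured spectrum \sep flattening
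\MSC[2020] 13H05 \sep 13C10 \sep 14E15 \sep 14F06
\end{keyword}

\end{frontmatter}

\section{Introduction}

Let $(R,\m)$ be a regular local ring of dimension $d$, and let $M$ be a reflexive $R$-module. We say that $M$ has an {\it isolated singularity} if $M$ is not free but $M_\p$ is free for every prime $\p\neq\m$. These modules correspond to the nontrivial vector bundles on the punctured spectrum of $R$, whose study goes back to Horrocks \cite{Hor1}. There are none if $d\le 2$. If $d=3$, then every reflexive module is free or has an isolated singularity. Thus a reflexive sheaf on a smooth algebraic threefold is a vector bundle away from finitely many points \cite{Har}.

There is an obvious way to attack such a point: blow it up, pull back the sheaf, and take the double dual. On a threefold the new sheaf again has only finitely many singular points, so the step can be repeated. The problem we consider is whether this process ends. A weaker form of the problem asks whether a vector bundle on the punctured spectrum extends, in any way at all, to a vector bundle on some iterated point blow-up. To our knowledge, neither question has been answered before.

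Much is known when larger centers are allowed. Rossi \cite{Ros} shows that a coherent sheaf becomes locally free modulo torsion on a suitable modification. By principalization of ideals, due to Hironaka \cite{Hir} in characteristic zero and available for threefolds in positive characteristic \cite{CP}, the modification can be taken to be a sequence of blow-ups with smooth centers. Bando and Siu \cite{BS} use such resolutions to construct Hermitian--Einstein metrics on stable reflexive sheaves. However, this method blows up curves even when the singularity is a point. The ideals that can be principalized by point blow-ups are the finitely supported ideals of Lipman \cite{Lip}, and already $(x,y^2,z^2)$ is not one of them. Extensions across the exceptional divisor of a single point blow-up are considered by Horrocks \cite{Hor2}, and more recently by Chen and Sun \cite{CS}, whose optimal extensions need not be locally free.

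We prove in Theorem~\ref{main} that if $R$ contains a field and has perfect residue field, then an isolated singularity cannot persist along an infinite sequence of local quadratic transforms. This holds in every dimension and characteristic. The global form of the result is Theorem~\ref{global}. For threefolds it says that the process above always ends in a vector bundle (Corollary~\ref{threefold}). We deduce the extension theorem for punctured spectra in Corollary~\ref{punctured}, and for holomorphic vector bundles in Corollary~\ref{holomorphic}.

The natural measure of the singularity, the length of $\Ext^1_R(M,R)$, can increase during the process (Example~\ref{increase}). We argue instead with the infinite sequence $\{R_n\}$ as a whole. In dimension two its union is a valuation ring by a theorem of Abhyankar \cite{Abh}, so every ideal eventually becomes principal. Examples of Shannon \cite{Sha} show that this fails in dimension three. Heinzer, Loper, Olberding, Schoutens and Toeniskoetter \cite{HLOST} describe the union in general, and we use two of their techniques: the orders of the transforms of an ideal are eventually constant, and sequences are divided according to whether they change direction infinitely often. In Proposition~\ref{stabilize} we apply the first of these to show that, from some stage on, it suffices to take the double dual only once.

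Our substitute for Abhyankar's theorem is Proposition~\ref{invariant}: ideals that are invariant under certain translations do eventually become principal. This is enough to flatten the family of translates of a given module (Proposition~\ref{flat}). Flattening by means of a Quot scheme is a classical device; see Raynaud and Gruson \cite{RG}. The point here is that the given quadratic transforms perform the flattening, with no further blowing up. The outcome is a bound on depth, Theorem~\ref{depth}, which rules out an isolated singularity. Section~6 contains examples that mark the limits of these results.

For undefined terms we refer to \cite{Mat}. A {\it local quadratic transform} of $R$ means the local ring of a {\it closed} point of the blow-up of $\m$, so it is regular of dimension $d$. Torsion-free and reflexive modules are assumed to be finitely generated. If $M$ is torsion-free and $B$ lies between $R$ and its quotient field $F$, then $BM$ denotes the $B$-span of $M$ in $M\otimes F$. We write $M^*$ for the dual of $M$, and we identify $M^{**}$ with the intersection of the localizations of $M$ at the height one primes.

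\section{The reflexive transforms of a module}

In this section we attach an ideal to a torsion-free module and follow its order along a sequence of quadratic transforms. The following notation is in force through Section~5.

\begin{setting}\label{set1}
We fix the following data.
\begin{itemize}
\item[(1)] $(R,\m)$ is a regular local ring of dimension $d\ge2$, and $F$ is its quotient field.
\item[(2)] $R=R_0\subset R_1\subset\cdots$ is an infinite sequence in which $(R_{n+1},\m_{n+1})$ is a local quadratic transform of $(R_n,\m_n)$.
\item[(3)] $x_n\in\m_n$ satisfies $\m_nR_{n+1}=x_nR_{n+1}$, and $X_n=x_0x_1\cdots x_{n-1}$, with $X_0=1$.
\item[(4)] $\ord_n$ is the order valuation of $R_n$, and $V_n$ is its valuation ring.
\end{itemize}
\end{setting}

The element $x_n$ is a regular parameter of both $R_n$ and $R_{n+1}$. The localization of $R_{n+1}$ at $x_nR_{n+1}$ is $V_n$. Its localization at any other height one prime is also a localization of $R_n$ at a height one prime.

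The {\it transform} of a nonzero ideal $I$ of $R_n$ is the ideal $I'=x_n^{-e}IR_{n+1}$, where $e=\ord_nI$. Transforms in later rings are defined by iteration. The next lemma is classical.

\begin{lemma}\label{order}
With this notation, $\ord_{n+1}I'\le\ord_nI$. If $I$ lies in no height one prime, then the same is true of $I'$.
\end{lemma}

\begin{proof}
Choose $f\in I$ of order $e$. The ring $R_{n+1}/x_nR_{n+1}$ is a localization of a polynomial ring over $R_n/\m_n$ at a maximal ideal. The image of $f/x_n^e$ in it is the dehomogenized initial form of $f$. This is a nonzero polynomial of degree at most $e$, so its order is at most $e$. Hence $\ord_{n+1}I'\le e$ and $I'\not\subseteq x_nR_{n+1}$. At every other height one prime of $R_{n+1}$, the ideals $I$ and $I'$ have the same extension.
\end{proof}

\begin{definition}
Let $M$ be a torsion-free module of rank $r\geq1$ over a regular local ring $A$ with quotient field $F$. Let $\det M$ be the image of $\bigwedge^rM$ in the line $\bigwedge^r(M\otimes F)$. Since $A$ is a UFD, we may write
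\[
\det M=D(M)\,\omega,
\]
where $\omega$ generates $(\det M)^{**}$ and $D(M)$ is an ideal of $A$ that lies in no height one prime.
\end{definition}

\begin{lemma}\label{det}
Let $M$ be a nonzero torsion-free $A$-module.
\begin{itemize}
\item[{\em (1)}] For a prime $\p$ of $A$, the module $M_\p$ is free if and only if $D(M)\not\subseteq\p$.
\item[{\em (2)}] The same $\omega$ serves for $M$ and for $M^{**}$, and $D(M)\subseteq D(M^{**})$.
\item[{\em (3)}] If $A=R_n$, then $D(R_{n+1}M)$ is the transform of $D(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $M_\p$ is free, then $D(M)_\p$ is principal, and so it is the unit ideal. Conversely, if $\det M_\p$ is cyclic, then it is generated by some $u_1\wedge\cdots\wedge u_r$ with $u_i\in M$. By Cramer's rule the $u_i$ form a basis of $M_\p$.

(2) We have $\det M\subseteq\det M^{**}$, with equality at the height one primes.

(3) This follows from Lemma~\ref{order}, since $\det(R_{n+1}M)=R_{n+1}\det M$.
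\end{proof}

Let $M_0$ be a nonzero reflexive $R$-module. Its {\it reflexive transforms} are the modules defined inductively by
\[
M_{n+1}=(R_{n+1}M_n)^{**}=(M_n\otimes_{R_n}R_{n+1})^{**}.
\]
In general $M_n$ is larger than $(R_nM_0)^{**}$; see Example~\ref{once}. The next proposition shows that the difference disappears if we start late enough. The use of eventually constant orders follows \cite[Lemma~5.2]{HLOST}.

\begin{proposition}\label{stabilize}
Assume Setting~\ref{set1}. There is an integer $e\ge0$ such that the following hold for all $m\gg0$ and all $n\ge m$.
\begin{itemize}
\item[{\em (1)}] $M_n=(R_nM_m)^{**}$.
\item[{\em (2)}] Both $D(M_n)$ and the transform of $D(M_m)$ in $R_n$ have order $e$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma~\ref{det}, the ideal $D(M_{n+1})$ contains the transform of $D(M_n)$. Hence the integers $\ord_nD(M_n)$ do not increase, by Lemma~\ref{order}. Let $m$ be any index from which on they have a constant value $e$.

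Put $N_n=R_nM_m$, so that $D(N_n)$ is the transform of $D(M_m)$. Statement (1) is clear for $n=m$. Suppose it holds for some $n\geq m$. Then $D(N_n)\subseteq D(M_n)$, and
\[
e=\ord_nD(M_n)\le\ord_nD(N_n)\le\ord_mD(M_m)=e.
\]
This proves (2) for $n$. Together with Lemma~\ref{det}(2), it also shows that the free $V_n$-modules $V_nN_n\subseteq V_nM_n$ have the same determinant. They are therefore equal. By (1), the modules $N_n$ and $M_n$ agree at the height one primes of $R_n$. Thus $N_{n+1}$ and $R_{n+1}M_n$ agree at all height one primes of $R_{n+1}$, which is (1) for $n+1$.
\end{proof}

\begin{definition}\label{direction}
For $n\ge1$, let $y_n=x_{n-1}/x_n\in R_{n+1}$. The sequence {\it changes direction at $n$} if $y_n$ is not a unit of $R_{n+1}$; cf.~\cite[Section~3]{HLOST}. Since $\ord_nx_{n-1}=1$, the prime element $x_n$ does not divide $y_n$. Hence at a change of direction, $x_n,y_n$ is a regular sequence in $\m_{n+1}$.
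\end{definition}

\begin{corollary}\label{straight}
Assume Setting~\ref{set1}, and suppose the sequence changes direction only finitely often. If each $M_n$ is free at the nonmaximal primes of $R_n$, then $M_n$ is free for $n\gg0$.
\end{corollary}

\begin{proof}
Choose $m$ as in Proposition~\ref{stabilize} and beyond the last change of direction. By Lemma~\ref{det}(1), the ideal $D(M_m)$ contains a power $x_m^h$. For every $n>m$ we then have
\[
x_m^h\in D(M_m)R_n\subseteq(x_m\cdots x_{n-1})^eR_n=x_m^{e(n-m)}R_n.
\]
This forces $e=0$. Hence $D(M_n)=R_n$ for $n\ge m$.
\end{proof}

\section{The Taylor maps of a sequence of quadratic transforms}

To treat sequences that change direction infinitely often, we work over a polynomial ring. The general case is reduced to this one in Section~5.

\begin{setting}\label{set2}
In addition to Setting~\ref{set1}, let $k$ be an algebraically closed field, let $t=(t_1,\ldots,t_d)$ be indeterminates, and assume $R=k[t]_{(t)}$. Let $s=(s_1,\ldots,s_d)$ be a second set of indeterminates.
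\end{setting}

Each $R_m$ is again the localization of a polynomial ring over $k$ at the origin. Thus Setting~\ref{set2} is preserved when finitely many initial terms of the sequence are discarded.

Let $T_n=\Der_k(R_n)/\m_n\Der_k(R_n)$ be the tangent space of $R_n$. Choose regular parameters $z_1=x_n,z_2,\ldots,z_d$ of $R_n$ so that $z_1'=z_1$ and $z_i'=z_i/z_1$, for $i\ge2$, are regular parameters of $R_{n+1}$. We call these {\it adapted parameters}. As derivations of $F$,
\[
x_n\frac{\partial}{\partial z_1}=z_1'\frac{\partial}{\partial z_1'}-\sum_{i\ge2}z_i'\frac{\partial}{\partial z_i'},
\qquad
x_n\frac{\partial}{\partial z_i}=\frac{\partial}{\partial z_i'}\quad(i\ge2).
\]
Hence multiplication by $x_n$ carries $\Der_k(R_n)$ into $\Der_k(R_{n+1})$ and induces a linear map $\rho_n:T_n\to T_{n+1}$. In adapted parameters,
\begin{equation}\label{rho}
\rho_n(c_1,c_2,\ldots,c_d)=(0,c_2,\ldots,c_d).
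\end{equation}

\begin{definition}
Let $T_\infty$ be the direct limit of the $T_n$ under the maps $\rho_n$. The sequence $\{R_n\}$ is {\it stable} if $T_0\to T_\infty$ is surjective.
\end{definition}

\begin{remark}\label{stable}
Since $\dim T_\infty\le d$, some $T_m$ maps onto $T_\infty$. Thus every sequence becomes stable after finitely many terms are discarded. If the sequence is stable and $m$ is given, then $T_0$ and $T_m$ have the same image in $T_n$ for $n\gg0$. Indeed, each vector in a basis of $T_m$ agrees with a vector of $T_0$ in $T_\infty$, and hence already in some $T_n$.
\end{remark}

We next show that the substitution $t\mapsto t+X_ns$ extends to $R_n$ and preserves the exceptional divisors. This is a form of the familiar rule for lifting differential operators through a blow-up; cf.~\cite{Gir}.

\begin{lemma}\label{taylor}
Assume Setting~\ref{set2}. For each $n$ there is a $k$-algebra homomorphism $\tau_n:R_n\to R_n[[s]]$ such that
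\begin{itemize}
\item[{\em (1)}] $\tau_n(t_i)=t_i+X_ns_i$ for $1\le i\le d$;
\item[{\em (2)}] $\tau_n(f)$ has constant term $f$ for every $f\in R_n$;
\item[{\em (3)}] $\tau_n(x_i)$ is a unit multiple of $x_i$ in $R_n[[s]]$ for every $i<n$.
\end{itemize}
\end{lemma}

\begin{proof}
For $n=0$, take the Taylor expansion. Given $\tau_n$, let $\tau:R_n\to R_{n+1}[[s]]$ be $\tau_n$ followed by the substitution $s\mapsto x_ns$. For $z\in\m_n$, all coefficients of $\tau(z)$ are divisible by $x_n$, and $\tau(z)/x_n$ has constant term $z/x_n$. In particular $\tau(x_n)/x_n$ is a unit.

The map $\tau$ is injective by (2), so it extends to the quotient fields. By the preceding paragraph, $\tau(z/x_n)$ lies in $R_{n+1}[[s]]$ and has constant term $z/x_n$. Thus $\tau$ maps $R_n[\m_n/x_n]$ into $R_{n+1}[[s]]$ and satisfies (2) there. Elements outside $\m_{n+1}$ go to units, so $\tau$ maps $R_{n+1}$ into $R_{n+1}[[s]]$. This is the required map $\tau_{n+1}$.
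\end{proof}

For an ideal $I$ of $R$, let $C_n(I)$ be the ideal of $R_n$ generated by the coefficients of the series $\tau_n(f)$, $f\in I$. It is the smallest ideal $C$ of $R_n$ with $\tau_n(I)\subseteq CR_n[[s]]$, so it can be computed from any set of generators of $I$.

\begin{lemma}\label{content}
Assume Setting~\ref{set2} and that the sequence is stable. If $I$ is a nonzero ideal of $R$, then for $n\gg0$ the ideal $C_n(I)$ is generated by a monomial in $x_0,\ldots,x_{n-1}$.
\end{lemma}

\begin{proof}
Let $I_n$ be the transform of $I$ in $R_n$. Then $IR_n=\mu_nI_n$, where $\mu_n$ is a monomial in $x_0,\ldots,x_{n-1}$. By Lemma~\ref{taylor}(3), the sets $\tau_n(I)$ and $\mu_n\tau_n(I_n)$ generate the same ideal of $R_n[[s]]$. Let $\overline\tau_n:R_n\to k[[s]]$ be the local homomorphism obtained from $\tau_n$ by reducing coefficients modulo $\m_n$. It suffices to prove that $\overline\tau_n(I_n)\neq0$ for $n\gg0$, since then $C_n(I)=\mu_nR_n$.

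By Lemma~\ref{order}, there are $m$ and $e$ with $\ord_nI_n=e$ for $n\ge m$. The claim is clear if $e=0$, so let $e>0$. Choose $g_m\in I_m$ of order $e$, and define $g_{n+1}=g_n/x_n^e\in I_{n+1}$ for $n\geq m$. By Lemma~\ref{order} applied to principal ideals, each $g_n$ has order exactly $e$. Let $G_n$ be its initial form, regarded as a polynomial function on $T_n$.

In adapted parameters,
\[
g_{n+1}\equiv G_n(1,z_2',\ldots,z_d')\pmod{z_1'}.
\]
Since $g_{n+1}\in\m_{n+1}^e$, the polynomial on the right has no terms of degree less than $e$. Hence $G_n$ does not involve its first variable, and $G_{n+1}(0,c_2,\ldots,c_d)=G_n(c_1,\ldots,c_d)$. By (\ref{rho}), this says that $G_{n+1}\circ\rho_n=G_n$. It follows that $G_n$ does not vanish identically on the image of $T_m$ in $T_n$.

The coefficient of $s_i$ in $\tau_n$ is a derivation of $R_n$, and by Lemma~\ref{taylor}(1) it equals $X_n\,\partial/\partial t_i$. Therefore the tangent map of $\overline\tau_n$ is the composite
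\[
\lambda_n=\rho_{n-1}\circ\cdots\circ\rho_0:k^d=T_0\longrightarrow T_n,
\]
and the part of $\overline\tau_n(g_n)$ of degree $e$ is $G_n\circ\lambda_n$. By Remark~\ref{stable}, the image of $\lambda_n$ is the image of $T_m$ for $n\gg0$. Thus $\overline\tau_n(g_n)\ne0$ for $n\gg0$.
\end{proof}

Let $w$, $w'$ and $t'=(t_1',\ldots,t_d')$ be further indeterminates. We call an ideal $\fa$ of $k[t,w]$ {\it invariant} if
\[
f(t+wt',\,ww')\in\fa\,k[t,w,t',w']\qquad\text{for all }f\in\fa.
\]
It is enough to check this condition on generators of $\fa$.

\begin{proposition}\label{invariant}
Assume Setting~\ref{set2} and that the sequence is stable. Let $\fa$ be a nonzero invariant ideal of $k[t,w]$, and let $\fa_n$ be the ideal of $R_n$ generated by the elements $f(t,X_n)$, $f\in\fa$. Then $\fa_n$ is a nonzero principal ideal for $n\gg0$.
\end{proposition}

\begin{proof}
Put $w_n=w/X_n$, and let $R_n'$ be the localization of $R_n[w_n]$ at $(\m_n,w_n)$. Since $w_{n+1}=w_n/x_n$, the $R_n'$ form a sequence of local quadratic transforms of $k[t,w]_{(t,w)}$, with the same elements $x_n$. Its tangent spaces are $T_n\oplus k$, and by (\ref{rho}) the maps between them are $\rho_n\oplus\mathrm{id}$. Hence this sequence is also stable.

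Let $\tau_n'$ be its Taylor maps, with the additional variable $s_0$ corresponding to $w$. For $f\in\fa$,
\[
\tau_n'(f)=f\bigl(t+X_ns,\;X_n(w_n+s_0)\bigr).
\]
This is a polynomial in $s$ and $s_0$. Its coefficients lie in $\fa_nR_n'$ because $\fa$ is invariant. Its value at $s=0$, $s_0=1-w_n$ is $f(t,X_n)$. Therefore $C_n(\fa R_0')=\fa_nR_n'$.

By Lemma~\ref{content}, for $n\gg0$ we have $\fa_nR_n'=\mu_nR_n'$ for a monomial $\mu_n$ in $x_0,\ldots,x_{n-1}$. Setting $w_n=0$ gives $\fa_n=\mu_nR_n$.
\end{proof}

\section{The depth of a uniform family of modules}

We continue to assume Setting~\ref{set2}. In this section we use Proposition~\ref{invariant} to bound the depth of modules that depend on $n$ only through powers of $X_n$.

\begin{definition}
A family of $R_n$-submodules $N_n\subseteq F^b$, $n\geq0$, is {\it uniform} if there are vectors $u_1,\ldots,u_a\in F^b$, integers $\ell_1,\ldots,\ell_a$ and scalars $c_n\in F^\times$ such that
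\[
N_n=c_n\sum_{j=1}^aR_n\,X_n^{\ell_j}u_j\qquad\text{for }n\gg0.
\]
Discarding the first $m$ terms of the sequence replaces $X_n$ by $X_n/X_m$, so it does not affect this property.
\end{definition}

We recall what is needed from the construction of the Quot scheme.

\begin{theorem}\label{quot}
{\em (Grothendieck \cite{Gro}; see also \cite{Nit})} Fix $a$, $d$ and a polynomial $\chi$. Flat families of quotients of $\cO_{\PP^d}^a$ with Hilbert polynomial $\chi$ are represented by a projective $k$-scheme $\Quot$. For $\delta\gg0$, put $P=H^0(\PP^d,\cO(\delta))^a$ and $q=\dim_kP-\chi(\delta)$. Then the following hold.
\begin{itemize}
\item[{\em (1)}] If $\cK$ is the kernel of such a family over a Noetherian $k$-algebra $B$, then $H^0(\cK(\delta))$ is a direct summand of $P\otimes_kB$ of rank $q$. It generates $\cK(\delta)$, and its formation commutes with base change.
\item[{\em (2)}] The assignment $\cK\mapsto\bigwedge^qH^0(\cK(\delta))$ is a closed immersion of $\Quot$ into the projective space of lines in $\bigwedge^qP$.
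\end{itemize}
\end{theorem}

\begin{proposition}\label{flat}
Assume Setting~\ref{set2} and that the sequence is stable. Let $u_1,\ldots,u_a\in k[t]^b$, and let $\ell_1,\ldots,\ell_a$ be nonnegative integers. Define an $R_n[s]$-linear map on the standard basis by
\[
\varphi_n:R_n[s]^a\longrightarrow F[s]^b,\qquad \varepsilon_j\longmapsto X_n^{-\ell_j}\,u_j(t+X_ns).
\]
\begin{itemize}
\item[{\em (1)}] The image of $\varphi_n$ is flat over $R_n$ for $n\gg0$.
\item[{\em (2)}] If all $\ell_j$ are zero, then the modules $\{\kappa(0)\mid\kappa\in\ker\varphi_n\}\subseteq R_n^a$ form a uniform family.
\end{itemize}
\end{proposition}

\begin{proof}
Let $K\subseteq k[s]^a$ be the module of relations among $u_1(s),\ldots,u_a(s)$. Regard $\mathbb A^d=\Spec k[s]$ as an open subset of $\PP^d$. Let $\cK\subseteq\cO_{\PP^d}^a$ be the coherent subsheaf of sections whose restriction to $\mathbb A^d$ lies in the sheaf defined by $K$. Apply Theorem~\ref{quot} to the Hilbert polynomial $\chi$ of $\cO^a/\cK$. We identify $P$ with the space of vectors in $k[s]^a$ of degree at most $\delta$. Then $H^0(\cK(\delta))=K\cap P$. Let $v$ generate the line $\bigwedge^q(K\cap P)$.

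Consider the linear operators on $P$, with coefficients in $k[t,w]$, given by
\[
\sigma_{t,w}\Bigl(\sum_jf_j(s)\,\varepsilon_j\Bigr)=\sum_jw^{\ell_j}f_j(t+ws)\,\varepsilon_j.
\]
They satisfy $\sigma_{t+wt',\,ww'}=\sigma_{t',w'}\circ\sigma_{t,w}$. Hence the vector $v(t,w)=(\bigwedge^q\sigma_{t,w})\,v$ satisfies
\begin{equation}\label{cocycle}
v(t+wt',\,ww')=\bigl({\textstyle\bigwedge^q}\sigma_{t',w'}\bigr)\,v(t,w).
\end{equation}
Thus the coordinates of $v(t,w)$ generate an invariant ideal of $k[t,w]$. It is nonzero because $v(0,1)=v$. By Proposition~\ref{invariant}, for $n\gg0$ the coordinates of $v(t,X_n)$ generate a nonzero principal ideal $\mu_nR_n$. We fix such an $n$.

(1) Since $X_n\ne0$, the substitution $s\mapsto t+X_ns$ is an $F$-automorphism of $F[s]$. Therefore
\[
\ker(\varphi_n\otimes F)=\sigma_{t,X_n}(K\otimes_kF).
\]
The substitution extends to an automorphism of $\PP^d_F$. Together with the diagonal matrix with entries $X_n^{\ell_j}$, it carries $\cK_F$ to a subsheaf of $\cO^a_{\PP^d_F}$ whose quotient again has Hilbert polynomial $\chi$. This subsheaf has module of sections $\ker(\varphi_n\otimes F)$ over $\mathbb A^d_F$. It defines the $F$-point of $\Quot$ with homogeneous coordinates $v(t,X_n)$.

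The coordinates of $\mu_n^{-1}v(t,X_n)$ generate the unit ideal of $R_n$. So this point extends to a morphism from $\Spec R_n$ to the ambient projective space. Since $R_n$ is a domain and $\Quot$ is closed, the morphism factors through $\Quot$. Restricting the corresponding family to $\mathbb A^d_{R_n}$, we obtain a submodule $K_n\subseteq R_n[s]^a$ such that $R_n[s]^a/K_n$ is flat over $R_n$ and $K_n\otimes F=\ker(\varphi_n\otimes F)$. A flat module has no torsion, so $K_n=\ker\varphi_n$. This proves (1).

(2) By Theorem~\ref{quot}(1), the $R_n[s]$-module $K_n$ is generated by a direct summand $L_n$ of $P\otimes R_n$ with $\bigwedge^qL_n=R_n\,\mu_n^{-1}v(t,X_n)$. If $q=0$, then $K_n=0$ and there is nothing to prove. Otherwise $L_n$ is generated by the contractions of $\mu_n^{-1}v(t,X_n)$ with the members of a basis of $\bigwedge^{q-1}P^*$.

Use the basis of $P$ consisting of the monomial vectors $s^\alpha\varepsilon_j$. For a subset $I$ of this basis, let $\deg I$ be the sum of the degrees of its members. If $I$ has $q$ members, let $v_I(t,w)$ be the corresponding coordinate of $v(t,w)$. By (\ref{cocycle}) we have $v(t,w)=(\bigwedge^q\sigma_{0,w})\,v(t,1)$, and so
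\[
v_I(t,w)=w^{\deg I}\,v_I(t,1).
\]
Now let $J$ have $q-1$ members. The value at $s=0$ of the contraction indexed by $J$ is
\[
\mu_n^{-1}X_n^{\deg J}\sum_{j:\ \varepsilon_j\notin J}\pm\, v_{J\cup\{\varepsilon_j\}}(t,1)\,\varepsilon_j.
\]
These vectors generate $\{\kappa(0)\mid\kappa\in K_n\}$, and the sum does not depend on $n$. Hence the family is uniform.
\end{proof}

\begin{corollary}\label{subspace}
Assume Setting~\ref{set2}. For every $F$-subspace $W$ of $F^a$, the modules $W\cap R_n^a$ form a uniform family.
\end{corollary}

\begin{proof}
We may assume the sequence is stable. Choose $u_1,\ldots,u_a\in k[t]^b$ whose space of $F$-linear relations is $W$, and form $\varphi_n$ with all $\ell_j=0$. If $\kappa\in\ker\varphi_n$, then $\kappa(0)\in W\cap R_n^a$.

Conversely, let $\xi\in W\cap R_n^a$. Then $\tau_n(\xi)$ is a relation among the vectors $u_j(t+X_ns)$ with coefficients in $R_n[[s]]$. Since $R_n[[s]]$ is flat over $R_n[s]$, it is an $R_n[[s]]$-linear combination of elements of $\ker\varphi_n$. Setting $s=0$ shows that $\xi=\kappa(0)$ for some $\kappa\in\ker\varphi_n$. Proposition~\ref{flat}(2) now applies.
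\end{proof}

\begin{theorem}\label{depth}
Assume Setting~\ref{set2}, and let $\{N_n\}$ be a uniform family of nonzero modules. If $n\gg0$ and the sequence changes direction at $n$, then $x_n,y_n$ is a regular sequence on $N_{n+1}$. In particular, $N_{n+1}$ has depth at least $2$.
\end{theorem}

\begin{proof}
We may assume the sequence is stable. Multiplying the modules by nonzero scalars does not affect the conclusion. So we may also assume that $N_n=\sum_jR_nX_n^{-\ell_j}u_j$, with $u_j\in k[t]^b$ and $\ell_j\ge0$.

Write $B=R_{n+1}$, $X=X_{n+1}$ and $N=N_{n+1}$. Let $H$ be the image of the map $\varphi_{n+1}$ of Proposition~\ref{flat}, and take $n$ so large that $H$ is flat over $B$. Let $\widetilde N$ and $\widetilde H$ be the $B[[s]]$-submodules of $B[[s]][1/X]^b$ generated by $N$ and $H$. Since $B[[s]]$ is flat over both $B$ and $B[s]$,
\[
\widetilde N\cong N\otimes_BB[[s]],\qquad \widetilde H\cong H\otimes_{B[s]}B[[s]].
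\]
In particular $\widetilde H$ is flat over $B$. By Definition~\ref{direction}, it follows that $x_n,y_n$ is a regular sequence on $\widetilde H$.

Define $\tau:B[[s]]\to B[[s]]$ by $\tau(\sum b_\alpha s^\alpha)=\sum\tau_{n+1}(b_\alpha)s^\alpha$. This ring homomorphism induces the identity on the associated graded ring of the ideal $(s)$, so it is an automorphism. By Lemma~\ref{taylor}(3), it multiplies each of $X$, $x_n$ and $y_n=x_{n-1}/x_n$ by a unit. It therefore acts on $B[[s]][1/X]^b$, and it sends $X^{-\ell_j}u_j$ to a unit multiple of $X^{-\ell_j}u_j(t+Xs)$. Thus $\tau(\widetilde N)=\widetilde H$.

Being unit multiples of $x_n,y_n$, the elements $\tau(x_n),\tau(y_n)$ form a regular sequence on $\widetilde H$. Applying $\tau^{-1}$, we find that $x_n,y_n$ is a regular sequence on $\widetilde N$. By faithful flatness it is a regular sequence on $N$.
\end{proof}

\section{The singularities of the reflexive transforms}

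Two lemmas allow us to pass from Setting~\ref{set1} to Setting~\ref{set2}. The first goes back to Horrocks \cite{Hor1}; see also \cite{Elk}. We include its short proof.

\begin{lemma}\label{algebraize}
Let $(A,\m)$ be a regular local ring. Let $M$ be a finitely generated $\widehat A$-module that is free at every nonmaximal prime. Then $M\cong N\otimes_A\widehat A$ for a finitely generated $A$-module $N$.
\end{lemma}

\begin{proof}
We use induction on the projective dimension of $M$, the case of a free module being clear. Choose an exact sequence
\[
0\longrightarrow M'\stackrel{\varphi}{\longrightarrow}\widehat A^{\,a}\longrightarrow M\longrightarrow0.
\]
By induction we may write $M'=N'\otimes_A\widehat A$. The module $\Ext^1(M,\widehat A^{\,a})$ has finite length, so it is killed by some $\m^h$. Hence every element of $\m^h\Hom(M',\widehat A^{\,a})$ factors through $\varphi$.

Since $\Hom(M',\widehat A^{\,a})$ is the completion of $\Hom_A(N',A^a)$, there is a map $\psi:N'\to A^a$ with $\widehat\psi-\varphi\in\m^{h+1}\Hom(M',\widehat A^{\,a})$. Then $\widehat\psi=(1+\eta)\varphi$ for a matrix $\eta$ with entries in $\m\widehat A$. The matrix $1+\eta$ is invertible, so we may take for $N$ the cokernel of $\psi$.
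\end{proof}

Call a local homomorphism $(A,\m)\to(A',\m')$ of regular local rings {\it admissible} if it is flat, $\m A'=\m'$, the field $A/\m$ is perfect, and $A'/\m'$ is algebraic over $A/\m$. A composite of admissible maps is admissible.

\begin{lemma}\label{basechange}
Let $A\to A'$ be admissible.
\begin{itemize}
\item[{\em (1)}] For each local quadratic transform $A_1$ of $A$, the map extends to an admissible map $A_1\to A_1'$, where $A_1'$ is a local quadratic transform of $A'$. Every local quadratic transform of $A'$ arises in this way.
\item[{\em (2)}] A finitely generated $A$-module $M$ is reflexive with an isolated singularity if and only if the same is true of $M\otimes_AA'$.
\item[{\em (3)}] Reflexive transforms commute with base change along the maps in {\em (1)}.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $k\subseteq k'$ be the residue fields. By flatness, the blow-up of $\m'$ is the base change of the blow-up of $\m$. On the exceptional divisors, the projection is $\PP^{d-1}_{k'}\to\PP^{d-1}_k$, where $d=\dim A$. It sends closed points to closed points because $k'/k$ is algebraic. The fiber over a closed point with residue field $k_1$ is $\Spec(k_1\otimes_kk')$. Since $k$ is perfect, $k_1\otimes_kk'$ is a finite product of fields algebraic over $k_1$. This gives (1).

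(2) and (3) Duals commute with flat base change. This proves (3) and, by faithful flatness, the assertion on reflexivity. For reflexive $M\neq0$ we have $D(M\otimes A')=D(M)A'$, again by flatness. This ideal is $\m'$-primary if and only if $D(M)$ is $\m$-primary, so Lemma~\ref{det}(1) gives (2).
\end{proof}

\begin{theorem}\label{main}
Assume Setting~\ref{set1}, and suppose that $R$ contains a field and has perfect residue field. Let $\{M_n\}$ be the reflexive transforms of a nonzero reflexive $R$-module.
\begin{itemize}
\item[{\em (1)}] There are infinitely many $n$ for which $M_n$ does not have an isolated singularity.
\item[{\em (2)}] If $\dim R=3$, then $M_n$ is free for $n\gg0$.
\end{itemize}
\end{theorem}

\begin{proof}
(1) Suppose not. The hypotheses on $R$ pass to each $R_n$, so we may assume that every $M_n$ has an isolated singularity.

Let $k$ be an algebraic closure of $R/\m$. By the Cohen structure theorem, there is an admissible map $R\to k[[t]]$. The map $k[t]_{(t)}\to k[[t]]$ is also admissible. By Lemma~\ref{algebraize}, the module $M_0\otimes_Rk[[t]]$ is extended from $k[t]_{(t)}$. Repeated use of Lemma~\ref{basechange} now carries the sequence and its modules first to $k[[t]]$ and then to $k[t]_{(t)}$. Thus we may assume Setting~\ref{set2}.

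By Corollary~\ref{straight}, the sequence changes direction infinitely often. By Proposition~\ref{stabilize}, after discarding finitely many terms we have $M_n=(R_nM_0)^{**}$ for all $n$. Consequently $M_n^*=\Hom_R(M_0,R_n)$. Let $g_1,\ldots,g_a$ generate $M_0$, and put
\[
W=\{(\lambda(g_1),\ldots,\lambda(g_a))\mid\lambda\in\Hom_R(M_0,F)\}\subseteq F^a.
\]
Then $M_n^*\cong W\cap R_n^a$, and these modules form a uniform family by Corollary~\ref{subspace}. Let $r=\dim_FW$. Taking $r$-fold wedge products of generators, we see that the modules $\det(W\cap R_n^a)\subseteq\bigwedge^rF^a$ also form a uniform family. They are isomorphic to the ideals $D(M_n^*)$. By Theorem~\ref{depth}, there is an $n$ for which $D(M_n^*)$ has depth at least $2$ as an $R_n$-module.

On the other hand, $M_n^*$ has an isolated singularity, because $M_n$ does. By Lemma~\ref{det}(1), the ideal $D=D(M_n^*)$ is $\m_n$-primary. Hence $H^1_{\m_n}(D)\cong R_n/D\neq0$, and $D$ has depth $1$. This contradiction proves (1).

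(2) By (1), some $M_n$ does not have an isolated singularity. In dimension three such a module is free, and the reflexive transforms of a free module are free.
\end{proof}

\section{Examples}

In the first three examples $R=k[x,y,z]_{(x,y,z)}$. We use the fact that a module of projective dimension one over a regular local ring is reflexive if it is free at all primes of height at most two. The first example shows that there is no bound on the number of steps, even in rank two.

\begin{example}\label{long}
Let $M=R^3/R\,(x,y,z^h)$, where $h\ge1$. Then $D(M)=(x,y,z^h)$. If $h=1$, every reflexive transform of $M$ is free. If $h>1$, the transform of $D(M)$ is a proper ideal in just one local quadratic transform, the one with parameters $x/z,y/z,z$. There the reflexive transform of $M$ has the same form as $M$, with $h-1$ in place of $h$. Thus the process takes exactly $h$ steps.
\end{example}

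The length of $\Ext^1(M,R)$ drops at each step of Example~\ref{long}. This is not so in general.

\begin{example}\label{increase}
A reflexive module $M$ over a three-dimensional regular local ring has projective dimension at most one. Dualizing a free resolution gives $\Ext^1(M,R)\cong H^2_\m(M^*)$.

Let $C$ be the graded $k[y,z]$-module with generators $e_1,\ldots,e_5$ of degree $0$ and relations
\[
ze_1=0,\qquad ye_i=ze_{i+1}\quad(1\le i\le4),\qquad ye_5=0.
\]
Its nonzero graded pieces have dimensions $5,4,3,2,1$. Let $\Phi(y,z)$ be the $5\times6$ matrix of these relations, and put $L=R^5/(\Phi R^6+\m^5R^5)$. Then $L$ has length $5^2+4^2+3^2+2^2+1^2=55$. Choose a presentation $\Psi:R^a\to R^5$ of $L$, and let $M$ be the cokernel of the transpose of $\Psi$. Then $M$ is reflexive and $\Ext^1(M,R)=L$.

Let $R_1$ be the local quadratic transform with parameters $x$, $y_1=y/x$, $z_1=z/x$. The dual of the reflexive transform $M_1$ is $\ker(\Psi\otimes R_1)$. Hence
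\[
\Ext^1(M_1,R_1)\cong H^2_{\m_1}(M_1^*)\cong H^0_{\m_1}(L\otimes R_1).
\]
Now $L\otimes R_1=R_1^5/(x\,\Phi(y_1,z_1)R_1^6+x^5R_1^5)$. Its submodule of multiples of $x$ is isomorphic to $C\otimes_kk[x]/(x^4)$, and the quotient is $(R_1/xR_1)^5$. Thus $\Ext^1(M_1,R_1)$ has length $15\cdot4=60>55$.
\end{example}

Theorem~\ref{main} fails if the double dual is taken only at the end.

\begin{example}\label{once}
Let $I=(z^2,\,xyz,\,y^4,\,x^4)$, and let $M$ be the quotient of $R^4$ by the vector of these four generators. Then $M$ is reflexive. Put $u=x/y$. For $n\ge1$, let $R_n$ be the iterated local quadratic transform with parameters
\[
u,\qquad p_n=\frac{y}{u^{n-1}},\qquad q_n=\frac{z}{y\,u^{n-1}}.
\]
Then
\[
IR_n=y^2u^{2n-2}J_n,\qquad J_n=(p_n^2,\;q_n^2,\;u\,p_nq_n).
\]
The class of $p_nq_n$ is a nonzero socle element of $R_n/J_n$. Hence $IR_n$ has projective dimension $2$, and its module of relations $\Hom_R(M,R_n)$ is not free. Therefore $(R_nM)^{**}$ is not free for any $n$.
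\end{example}

Finally, statement (2) of Theorem~\ref{main} is special to dimension three.

\begin{example}\label{four}
Let $R=k[t_1,\ldots,t_4]_{(t)}$ and $M=R^4/R\,(t_1,t_2,t_3^2,t_4^2)$. This module has an isolated singularity. In the $t_3$-chart of the blow-up, its reflexive transform is the cokernel of a vector whose entries generate the ideal $(t_1/t_3,\,t_2/t_3,\,t_3)$. It fails to be locally free along a line in the exceptional divisor, and further point blow-ups cannot remove this curve.
\end{example}

\section{When point blow-ups produce a vector bundle}

We now state the global consequences of Theorem~\ref{main}. A closed point is an {\it isolated singular point} of a reflexive sheaf if the stalk there has an isolated singularity.

\begin{setting}\label{set3}
Let $\cM_0$ be a coherent reflexive sheaf on $Y_0$, where one of the following holds.
\begin{itemize}
\item[(1)] $Y_0$ is a regular Noetherian integral scheme whose local rings at closed points contain a field and have perfect residue fields. For example, $Y_0$ may be a smooth variety over a perfect field.
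\item[(2)] $Y_0$ is a complex manifold, and $\cM_0$ has only finitely many isolated singular points. The latter condition is automatic if $Y_0$ is compact.
\end{itemize}
For $n\ge0$, let $\pi_n:Y_{n+1}\to Y_n$ be the blow-up of the set $Z_n$ of isolated singular points of $\cM_n$, and let $\cM_{n+1}=(\pi_n^*\cM_n)^{**}$.
\end{setting}

Since $\pi_n$ is an isomorphism away from $Z_n$, we have $\pi_n(Z_{n+1})\subseteq Z_n$. Each $Z_n$ is finite. Indeed, its points are irreducible components of the non-free locus of $\cM_n$, and in case (2) they lie in a compact set.

\begin{theorem}\label{global}
Assume Setting~\ref{set3}. Then $Z_n$ is empty for $n\gg0$.
\end{theorem}

\begin{proof}
Otherwise all the finite sets $Z_n$ are nonempty. By K\"onig's lemma, there are points $P_n\in Z_n$ with $\pi_n(P_{n+1})=P_n$ for all $n$. In case (1), the local rings at these points form a sequence as in Setting~\ref{set1}. The stalks of the $\cM_n$ are the reflexive transforms of the stalk of $\cM_0$, and they all have isolated singularities. This contradicts Theorem~\ref{main}(1).

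In case (2), the local ring at $P_{n+1}$ is an admissible extension of a local quadratic transform of the local ring at $P_n$. By Lemma~\ref{basechange}(1) and induction, there is a sequence $\{R_n\}$ of local quadratic transforms of $R=\cO_{Y_0,P_0}$ with compatible admissible maps $R_n\to\cO_{Y_n,P_n}$. Parts (2) and (3) of that lemma lead to the same contradiction.
\end{proof}

\begin{corollary}\label{threefold}
Let $Y_0$ be a smooth threefold over a perfect field or a compact complex threefold, and let $\cM_0$ be a coherent reflexive sheaf on $Y_0$. Then $\cM_n$ is locally free for $n\gg0$, and its direct image on $Y_0$ is $\cM_0$.
\end{corollary}

\begin{proof}
On a threefold, $Z_n$ is the whole non-free locus of $\cM_n$. So the first assertion follows from Theorem~\ref{global}. The natural map $\cM_n\to\pi_{n*}\cM_{n+1}$ is an isomorphism outside a finite set. Its source is reflexive and its target is torsion-free, so it is an isomorphism.
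\end{proof}

\begin{corollary}\label{punctured}
Let $R$ be a three-dimensional regular local ring that contains a field and has perfect residue field. Every vector bundle on the punctured spectrum of $R$ extends to a vector bundle on a scheme obtained from $\Spec R$ by finitely many blow-ups of closed points.
\end{corollary}

\begin{proof}
Extend the bundle to a coherent sheaf on $\Spec R$, let $\cM_0$ be its double dual, and apply Theorem~\ref{global}.
\end{proof}

\begin{corollary}\label{holomorphic}
Let $Y$ be a complex manifold of dimension three, and let $Z\subseteq Y$ be finite. Every holomorphic vector bundle on $Y\setminus Z$ extends to a holomorphic vector bundle on a manifold obtained from $Y$ by finitely many blow-ups of points lying over $Z$.
\end{corollary}

\begin{proof}
A holomorphic vector bundle on the complement of an analytic set of codimension at least three in a complex manifold extends to a coherent sheaf \cite{FG,Siu}. Apply Theorem~\ref{global} to the double dual of such an extension.
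\end{proof}

\begin{remark}
The construction in Setting~\ref{set3} involves no choices. It therefore commutes with restriction to open sets, and every automorphism of the pair $(Y_0,\cM_0)$ lifts to $(Y_n,\cM_n)$. Our use of Taylor maps leaves open the cases of mixed characteristic and of imperfect residue fields. We also do not know whether Corollary~\ref{punctured} holds in dimension at least four. By Example~\ref{four}, a proof would need extensions other than the reflexive transforms.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Abh} S.~Abhyankar, On the valuations centered in a local domain, Amer. J. Math. 78 (1956), 321--348.

\bibitem{BS} S.~Bando and Y.-T.~Siu, Stable sheaves and Einstein--Hermitian metrics, Geometry and analysis on complex manifolds, 39--50, World Scientific, River Edge, NJ, 1994.

\bibitem{CS} X.~Chen and S.~Sun, Algebraic tangent cones of reflexive sheaves, Int. Math. Res. Not. (2020), no.~24, 10042--10063.

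\bibitem{CP} V.~Cossart and O.~Piltant, Resolution of singularities of threefolds in positive characteristic I, J. Algebra 320 (2008), 1051--1082.

\bibitem{Elk} R.~Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973), 553--603.

\bibitem{FG} J.~Frisch and J.~Guenot, Prolongement de faisceaux analytiques coh\'erents, Invent. Math. 7 (1969), 321--343.

\bibitem{Gir} J.~Giraud, Contact maximal en caract\'eristique positive, Ann. Sci. \'Ecole Norm. Sup. (4) 8 (1975), 201--234.

\bibitem{Gro} A.~Grothendieck, Techniques de construction et th\'eor\`emes d'existence en g\'eom\'etrie alg\'ebrique IV: les sch\'emas de Hilbert, S\'eminaire Bourbaki 1960/61, Exp.~221.

\bibitem{Har} R.~Hartshorne, Stable reflexive sheaves, Math. Ann. 254 (1980), 121--176.

\bibitem{HLOST} W.~Heinzer, K.~A.~Loper, B.~Olberding, H.~Schoutens and M.~Toeniskoetter, Ideal theory of infinite directed unions of local quadratic transforms, J. Algebra 474 (2017), 213--239; arXiv:1505.06445.

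\bibitem{Hir} H.~Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, Ann. of Math. (2) 79 (1964), 109--326.

\bibitem{Hor1} G.~Horrocks, Vector bundles on the punctured spectrum of a local ring, Proc. London Math. Soc. (3) 14 (1964), 689--713.

\bibitem{Hor2} G.~Horrocks, Vector bundles on the punctured spectrum of a local ring II, Vector bundles and differential equations (Nice, 1979), Progr. Math. 7, Birkh\"auser, Boston, 1980.

\bibitem{Lip} J.~Lipman, On complete ideals in regular local rings, Algebraic geometry and commutative algebra, Vol.~I, 203--231, Kinokuniya, Tokyo, 1988.

\bibitem{Mat} H.~Matsumura, Commutative Ring Theory, Cambridge Univ. Press, Cambridge, 1986.

\bibitem{Nit} N.~Nitsure, Construction of Hilbert and Quot schemes, Fundamental algebraic geometry, 105--137, Math. Surveys Monogr. 123, Amer. Math. Soc., Providence, RI, 2005.

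\bibitem{RG} M.~Raynaud and L.~Gruson, Crit\`eres de platitude et de projectivit\'e, Invent. Math. 13 (1971), 1--89.

\bibitem{Ros} H.~Rossi, Picard variety of an isolated singular point, Rice Univ. Studies 54 (1968), no.~4, 63--73.

\bibitem{Sha} D.~Shannon, Monoidal transforms of regular local rings, Amer. J. Math. 95 (1973), 294--320.

\bibitem{Siu} Y.-T.~Siu, Extending coherent analytic sheaves, Ann. of Math. (2) 90 (1969), 108--143.

\end{thebibliography}

\end{document}
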